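\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ND}{\mathcal{N}}
\newcommand{\st}{\omega_{\mathrm{st}}}
\newcommand{\eps}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title[Darboux's theorem for rough forms]{Darboux's theorem for continuous and bounded measurable symplectic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
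\subjclass[2020]{53D05, 35F50, 46E35, 42B37, 49J45}
\keywords{Darboux theorem, Moser stability, pullback equation, critical space, laminates}

\begin{abstract}
We prove that every continuous symplectic form has Darboux charts. They are
homeomorphisms which lie, with their inverses, in $W^{1,p}$ for all finite $p$.
Moser's stability theorem holds in the same class. For measurable forms with
mean oscillation at most $\eps$ we obtain charts for $p\le c/\eps$. In every
dimension at least four this is optimal up to the constant: there is a form
within $\eps$ of the standard one which has no $W^{1,p}$ chart on any open set
for $p=4+55/\eps$.
\end{abstract}
\maketitle

\section{Introduction}

Darboux's theorem \cite{Dar} says that smooth symplectic forms have no local
invariants, and Moser's theorem \cite{Mos} that on a closed manifold they have
no non-trivial deformations within a cohomology class. The regularity needed
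for these two statements has been studied at length, see the monograph
\cite{CDK} and also \cite{BD,DGK,BDMT}.

Our subject is the equation behind both of them,
\begin{equation}\label{e:pull}
  \Phi^*\st=\omega,\qquad \st=\sum_{i=1}^n dx_{2i-1}\wedge dx_{2i}.
\end{equation}
Here $\omega$ is a given closed nondegenerate $2$-form on an open subset of
$\R^{2n}$, and the map $\Phi$ is unknown. We assume only that $\omega$ is
continuous, or bounded and measurable. Forms of this kind come, for instance,
from K\"ahler potentials of class $C^2$ or $C^{1,1}$, and from piecewise linear
symplectic geometry \cite{BeDi}.

To our knowledge it has been open, for every $n\ge2$, whether a continuous
symplectic form has Darboux charts at all. The vector field in the
Moser--Weinstein proof \cite{Mos,Wei} contains the inverse of an interpolated
form, so it is merely continuous and need not generate a flow.

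The best known result concerns H\"older forms. Bandyopadhyay and Dacorogna
\cite{BD} (see also \cite{CDK}) proved that a form of class $C^{k,\alpha}$,
with $k\ge0$ and $0<\alpha<1$, has charts of class $C^{k+1,\alpha}$. Dacorogna,
Gangbo and Kneuss \cite{DGK} obtained such charts from an elliptic system. For
more singular forms, H\"ormann, Konjik and Kunzinger \cite{HKK} constructed
coordinates which are generalized functions, that is, classes of
regularizing families.

More is known for $n=1$, where \eqref{e:pull} is the prescribed Jacobian
equation of Dacorogna and Moser \cite{DM}. For continuous densities Rivi\`ere
and Ye \cite{RY} found bi-H\"older solutions, and Caffarelli's theory of the
Monge--Amp\`ere equation \cite{Ca1,Ca2} gives local solutions in every
$W^{1,p}$ with $p<\infty$. Burago and Kleiner \cite{BK} and McMullen \cite{McM}
showed that there may be no bi-Lipschitz solution, see also \cite{Tak}. These
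arguments deal with a single equation, whereas \eqref{e:pull} consists of
$n(2n-1)$ equations for $2n$ unknowns.

We settle the continuous case in all dimensions. A continuous symplectic form
has charts which are in $W^{1,p}$, together with their inverses, for every
$p<\infty$. If the form is only measurable, with mean oscillation at most
$\eps$, the same holds for $p\le c/\eps$. For $n\ge2$ we show that the
integrability cannot be improved in the first statement, and that the order
$1/\eps$ is sharp in the second.

Let $\ND_K$ be the set of nondegenerate skew forms with $|\omega|\le K$ and
$|\omega^{-1}|\le K$, where the $dx_i\wedge dx_j$, $i<j$, are orthonormal. A
\emph{measurable symplectic form} is a $2$-form which is closed in the sense of
distributions and takes values in some $\ND_K$. A \emph{solution} of
\eqref{e:pull} is a map in $W^{1,p}$, $p>2$, which satisfies the equation almost
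everywhere. It is a \emph{Darboux chart of class $W^{1,p}$} if it is a
homeomorphism between open sets and its inverse is in $W^{1,p}$ as well. Since
$d\Phi^i\wedge d\Phi^j=d(\Phi^i\,d\Phi^j)$, the pullback of a constant $2$-form
$\vartheta$ by a $W^{1,p}$ map is closed, and
\begin{equation}\label{e:weak}
  \Phi_j\rightharpoonup\Phi\ \text{ in }W^{1,p}
  \qquad\Longrightarrow\qquad
  \Phi_j^*\vartheta\rightharpoonup\Phi^*\vartheta\ \text{ in }L^{p/2}.
\end{equation}

Equation \eqref{e:pull} is invariant under
$(\omega(x),\Phi(x))\mapsto(\omega(\lambda x),\lambda^{-1}\Phi(\lambda x))$, so
$L^\infty$ and $BMO$ are critical spaces for $\omega$. We run Moser's argument
along the heat flow of $\omega$, as was done for densities in \cite{ASV,KM}.
The gradient of the resulting vector field $X$ is of size $\eps/t$, which is
not integrable in time. We make up for this with the scale invariant quantity
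\begin{equation}\label{e:carleson}
  \sup_{x,r}\ \frac1{r^{2n}}\int_0^{r^2}\int_{B_r(x)}|X|^2\,dy\,dt,
\end{equation}
which Koch and Tataru \cite{KT} used for the Navier--Stokes equations.

Section~\ref{sec:FS} introduces the spaces built on \eqref{e:carleson}, and
Section~\ref{sec:ex} identifies forms which are small in them. In
Section~\ref{sec:flow} we estimate the flow and prove Darboux's theorem.
Section~\ref{sec:global} treats closed manifolds. The counterexamples are
constructed in Section~\ref{sec:opt}.

\section{Function spaces}\label{sec:FS}

Let $M$ be a closed Riemannian manifold of dimension $d=2n$. For the local
problem $M$ will be the flat torus $\T=\R^d/(10\Z)^d$. Constants may depend on
$M$, but not on $p$, $\eps$ or $T$. For a smooth tensor field $X$ on $M$
depending on $t\in(0,T]$, with $T\le1$, put
\[
  \mu_X=|X|^2+t|\nabla X|^2+t^2|\nabla^2X|^2
\]
and
\[
  \|X\|_{\X_T}^2=\sup_{t\le T}t\|\mu_X(t)\|_\infty
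   +\sup_{x\in M,\ r^2\le T}\frac1{r^d}\int_0^{r^2}\int_{B_r(x)}\mu_X\,dy\,dt .
\]
This is the norm of \cite{KT}, with derivatives included as in \cite{GPS}.

Given a bounded measurable $2$-form $\omega$ on $M$, let
$\omega_t=e^{-t(dd^*+d^*d)}\omega$ and define the seminorms
\[
  [\omega]_T=\|\nabla\omega_t\|_{\X_T},\qquad
  [\omega]_0=\lim_{T\downarrow0}[\omega]_T .
\]
If $\omega$ is closed, then $\omega_t$ is closed and cohomologous to $\omega$,
and $\partial_t\omega_t=-dd^*\omega_t$. In the flat case we write
$\langle\omega\rangle_B$ for the mean over a ball $B$, and $\|\omega\|_{BMO}$
for the supremum of $\langle|\omega-\langle\omega\rangle_B|\rangle_B$ over all
balls in the domain. The following facts are standard.

\begin{proposition}\label{p:heat}
For every bounded measurable $2$-form $\omega$ on $M$,
\begin{equation}\label{e:Linfty}
  \sup_{t\le1}\|\omega_t\|_\infty+[\omega]_1\le C\|\omega\|_\infty .
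\end{equation}
If $M=\T$, then also
\begin{equation}\label{e:BMO}
  \sup_{t\le1,\ x\in\T}\bigl|\omega_t(x)-\langle\omega\rangle_{B_{\sqrt t}(x)}\bigr|
  +[\omega]_1\le C\|\omega\|_{BMO}.
\end{equation}
\end{proposition}

\begin{proof}
By the Weitzenb\"ock formula,
\[
  (\partial_t-\Delta)|\omega_t|^2+2|\nabla\omega_t|^2\le C|\omega_t|^2 .
\]
The maximum principle bounds $\|\omega_t\|_\infty$. Integrating against a
cut-off function at scale $r\le1$, we then find
\[
  \int_0^{r^2}\int_{B_{2r}(x)}\bigl(|\nabla\omega_t|^2+|\omega_t|^2\bigr)\,dy\,dt
  \le Cr^d\|\omega\|_\infty^2 .
\]
The pair $(\omega_t,\nabla\omega_t)$ solves a heat equation with smooth zero
order coefficients. Interior estimates therefore give
\[
  \mu_{\nabla\omega_t}(t,x)\le Ct^{-1-\frac d2}\int_{t/2}^t\int_{B_{\sqrt t}(x)}
  \bigl(|\nabla\omega_s|^2+|\omega_s|^2\bigr)\,dy\,ds .
\]
The last two inequalities bound the first term of $[\omega]_1^2$ and, by
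Fubini's theorem, the second one.

On $\T$ the heat flow acts on each coefficient separately, and the interior
estimate holds without the term $|\omega_s|^2$. The integral of
$|\nabla\omega_t|^2$ above is at most $Cr^d\|\omega\|_{BMO}^2$ by the Carleson
measure estimate for $BMO$ functions \cite[Chapter~IV, \S4.3]{Ste}. For the
first term in \eqref{e:BMO}, observe that the mean of
$|\omega-\langle\omega\rangle_{B_{\sqrt t}(x)}|$ over $B_{2^j\sqrt t}(x)$ is at
most $C(1+j)\|\omega\|_{BMO}$, and sum against the Gaussian.
\end{proof}

We will use the integral part of the norm through a bounded supersolution of
the heat equation. This is a parabolic version of Uchiyama's device for
Carleson measures, see \cite[Appendix~3]{Nik}.

\begin{lemma}\label{l:super}
There is $C_0>0$ with the following property. Let $\|X\|_{\X_T}\le\eps$, let
$a=C_0\eps^2$ and let $0<s<T$. Then there is a smooth function $F$ on
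$[s,T]\times M$ such that
\[
  F(s)=0,\qquad 0\le F\le2a,\qquad
  (\partial_t-\Delta)F\ge\mu_X+\frac{|\nabla F|^2}{2a}.
\]
\end{lemma}

\begin{proof}
Let $b\ge0$ solve $(\partial_t-\Delta)b=\mu_X$ with $b(s)=0$. We split Duhamel's
formula at $t/2$ and use the Gaussian upper bound for the heat kernel
\cite{LY}:
\[
  b(t,x)\le\int_{t/2}^t\frac{\eps^2}\tau\,d\tau
   +Ct^{-\frac d2}\int_0^{t/2}\int_M e^{-\dist(x,y)^2/Ct}\mu_X(\tau,y)\,dy\,d\tau .
\]
Cover $M$ by balls of radius $\sqrt t$ with bounded overlap. The integral of
$\mu_X$ over $(0,t)$ and one such ball is at most $\eps^2t^{d/2}$, and the
Gaussian factors have a bounded sum. Hence $b\le C_0\eps^2=a$. Now take
$F=2a\log(1+b/a)$, for which
\[
  (\partial_t-\Delta)F=\frac{2a}{a+b}\,\mu_X+\frac{|\nabla F|^2}{2a}.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:ex}

The construction of Section~\ref{sec:flow} applies to forms on a closed
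manifold for which $[\omega]_T$ is small for some $T$, and it yields every
finite exponent if $[\omega]_0=0$. We now describe such forms.

\begin{lemma}\label{l:vanish}
Let $\omega$ be a bounded measurable $2$-form on $M$.
\begin{itemize}
\item For every continuous $2$-form $\sigma$ we have
$[\omega]_0\le C\|\omega-\sigma\|_\infty$. In particular $[\omega]_0=0$ if
$\omega$ is continuous.
\item If $M=\T$ and $\omega\in VMO$, then $[\omega]_0=0$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\sigma$ is smooth, then $\mu_{\nabla\sigma_t}$ is bounded, so that
$[\sigma]_T=O(\sqrt T)$ and $[\omega]_0\le[\omega-\sigma]_1$. Smooth forms are
dense in $C^0$, and by \cite{Sar} also in $VMO$. Both claims follow from
Proposition~\ref{p:heat}.
\end{proof}

The next lemma transfers the local problem to the torus.

\begin{lemma}\label{l:local}
Let $\omega$ be a bounded closed $2$-form on $B_4\subset\R^d$ with
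$\|\omega\|_{BMO}\le\eps$. Then there is a bounded closed $2$-form
$\tilde\omega$ on $\T$ with $\tilde\omega=\omega$ on $B_2$ and
$\|\tilde\omega\|_{BMO}\le C\eps$. If $\omega$ is in $VMO$, so is
$\tilde\omega$.
\end{lemma}

\begin{proof}
Let $\bar\omega=\langle\omega\rangle_{B_3}$. The John--Nirenberg inequality
gives $\|\omega-\bar\omega\|_{L^{2d}(B_3)}\le C\eps$. By the Poincar\'e lemma in
Sobolev spaces \cite{IL} we have $\omega-\bar\omega=d\alpha$ on $B_3$, with
$\|\alpha\|_{W^{1,2d}}\le C\eps$. In particular $\alpha$ is continuous and
$|\alpha|\le C\eps$. Fix a cut-off function $\chi\in C_c^\infty(B_3)$ equal to
$1$ on $B_2$ and set
\[
  \tilde\omega=\bar\omega+d(\chi\alpha)
  =\bar\omega+\chi(\omega-\bar\omega)+d\chi\wedge\alpha .
\]
The last term is continuous and bounded by $C\eps$. On a ball $B$ of radius
$r\le1/4$ which meets $B_3$, the mean oscillation of $\chi(\omega-\bar\omega)$
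is at most twice that of $\omega$, plus
\[
  Cr|\langle\omega\rangle_B-\bar\omega|\le C\eps r\log(1/r).
\]
On larger balls it is at most $C\|\omega-\bar\omega\|_{L^1(B_3)}\le C\eps$.
\end{proof}

\begin{example}
Near the origin, $\st+\frac14d\bigl(\sin(\log\log|x|^{-1})\,x_1\,dx_2\bigr)$ is
a measurable symplectic form. It is discontinuous, but it lies in $W^{1,d}$ and
hence in $VMO$.
\end{example}

\begin{example}
Let $\varphi$ be a real function of class $C^{1,1}$ on a domain in
$\mathbf C^n$ with $|i\partial\bar\partial\varphi|\le\eps<1$. Then
$\st+i\partial\bar\partial\varphi$ is a measurable symplectic form with mean
oscillation at most $2\eps$. It need not be in $VMO$.
\end{example}

\section{The flow argument}\label{sec:flow}

For a vector field $X\in\X_T$ let $\Phi_t:M\to M$ be its flow from time $t$ to
time $T$. The pointwise part of the norm makes $\Phi_t$ converge as
$t\downarrow0$, compare \cite{ZZ}, but it allows $D\Phi_t$ to grow like a power
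of $1/t$. The main estimate of the paper says that there is no such growth in
$L^p$. It is a matrix analogue of the passage from a Carleson condition to a
reverse H\"older inequality for scalar weights \cite{FKP}.

\begin{lemma}\label{l:flow}
There are $c_1,C>0$ such that the following holds whenever $p\ge2$ and
$\|X\|_{\X_T}\le c_1/p$. As $t\downarrow0$, the maps $\Phi_t$ and $\Phi_t^{-1}$
converge uniformly to a homeomorphism $\Phi$ and to its inverse. Each
trajectory of $X$ has length less than $\sqrt T$, and
\begin{equation}\label{e:Lp}
  \sup_{0<t\le T}\|D\Phi_t\|_{L^p(M)}\le C .
\end{equation}
\end{lemma}

\begin{proof}
Put $\eps=c_1/p$ and $\mu=\mu_X$. We may assume $(6+p+d)\eps\le1/4$. We have
$|X|\le\eps t^{-1/2}$ and $|\nabla X|\le\eps/t$. So trajectories have length at
most $2\eps\sqrt T$, and $\Phi_t$ has Lipschitz constant at most $t^{-\eps}$.
It follows that
\[
  |\partial_t\Phi_t|\le\eps t^{-\frac12-\eps},\qquad
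  |\partial_t\Phi_t^{-1}|\le\eps t^{-\frac12}.
\]
Both families thus converge uniformly, and the limits are inverse to each
other.

To prove \eqref{e:Lp}, embed $M$ isometrically in some $\R^m$ and view
$u(t,x)=\Phi_t(x)$ as a function with values in $\R^m$. With
$D_t=\partial_t+\nabla_X$ we have $D_tu=0$. Differentiating once and twice,
\[
\begin{gathered}
  D_t\nabla_iu=-\nabla_iX^j\,\nabla_ju,\\
  |D_t\nabla^2u|\le2|\nabla X||\nabla^2u|+C\bigl(|\nabla^2X|+|X|\bigr)|\nabla u|,
\end{gathered}
\]
where the term with $|X|$ comes from the curvature. As $\nabla u$ never
vanishes, the functions
\[
  W=|\nabla u|^p,\qquad z=\frac{|\nabla^2u|^2}{|\nabla u|^2}
\]
are smooth. They satisfy
\begin{equation}\label{e:pointwise}
  t|D_tW|\le p\eps W,\qquad t|D_tz|\le6\eps z+C\sqrt{z\mu},\qquad
  |\nabla W|\le pW\sqrt z .
\end{equation}
Moreover, if $g$ denotes the metric,
\begin{equation}\label{e:Weq}
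  \partial_tW+\Div(WX)=S_{ij}\nabla^iX^j,\qquad
  S_{ij}=W\Bigl(g_{ij}-p\,\frac{\nabla_iu\cdot\nabla_ju}{|\nabla u|^2}\Bigr),
\end{equation}
and $|S|\le CpW$, $|\nabla S|\le Cp^2W\sqrt z$. At time $T$ the map $u$ is the
embedding, so $z(T)\le C$ and $E:=\int_MW(T)=d^{p/2}\operatorname{vol}(M)$.

Fix $s\in(0,T)$, take $F$ and $a$ from Lemma~\ref{l:super}, and consider the
finite quantities
\[
  N=\int_s^T\!\!\int_MW\mu,\qquad Z=\int_s^T\!\!\int_MWz,\qquad
  G=\int_s^T\!\!\int_MW|\nabla F|^2 .
\]
We first bound $Z$ by $N$. By \eqref{e:pointwise},
\[
\begin{aligned}
  \frac d{dt}\int_MtzW
   &=\int_M\bigl(zW+tD_t(zW)+tzW\Div X\bigr)\\
   &\ge\bigl(1-(6+p+d)\eps\bigr)\int_MzW-C\int_MW\sqrt{z\mu}\\
   &\ge\frac12\int_MzW-C\int_MW\mu .
\end{aligned}
\]
Integration over $[s,T]$ gives
\begin{equation}\label{e:Z}
  Z\le C(E+N).
\end{equation}

Next we multiply the inequality for $F$ by $W$, integrate by parts and use
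\eqref{e:Weq}:
\[
\begin{aligned}
  N+\frac G{2a}
   &\le\int_MW(T)F(T)+\int_s^T\!\!\int_M\bigl(\nabla W\cdot\nabla F-F\partial_tW\bigr)\\
   &\le2aE+\int_s^T\!\!\int_M\bigl(\nabla W\cdot\nabla F-WX\cdot\nabla F
        +X^j\nabla^i(FS_{ij})\bigr)\\
   &\le2aE+Cp\sqrt G\,\bigl(\sqrt Z+\sqrt N\bigr)+Cap^2\sqrt{ZN}.
\end{aligned}
\]
Young's inequality absorbs $G$. Together with \eqref{e:Z} and $a=C_0\eps^2$ we
obtain
\[
  N\le2aE+Cap^2(N+Z)\le Cp^2\eps^2(E+N)=Cc_1^2(E+N).
\]
If $c_1$ is small, then $N\le E$ and $Z\le CE$. Finally we integrate
\eqref{e:Weq} and move the derivative from $X$ to $S$:
\[
  \int_MW(s)\le E+Cp^2\sqrt{ZN}\le Cp^2E .
\]
Taking $p$-th roots proves \eqref{e:Lp}.
\end{proof}

We apply this to Moser's vector field for the path $t\mapsto\omega_t$.

\begin{proposition}\label{p:moser}
For every $K$ there is $c_2>0$ with the following property. Let $p>2$, let
$U\subset M$ be open, and let $\omega$ be a bounded closed $2$-form on $M$ with
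$[\omega]_T\le c_2/p$. Assume that for $0<t\le T$ the form $\omega_t$ takes
values in $\ND_K$ on the $\sqrt T$-neighbourhood of $U$. Then there is a
homeomorphism $\Phi$ of $M$, isotopic to the identity and moving points by at
most $\sqrt T$, such that
\[
  \Phi\in W^{1,p}(M),\qquad\Phi^{-1}\in W^{1,p}_\loc(\Phi(U)),\qquad
  \Phi^*\omega_T=\omega\ \text{ a.e.\ in }U .
\]
If $[\omega]_0=0$, the same map has these properties for every finite
exponent.
\end{proposition}

\begin{proof}
Let $\psi$ be a smooth function on $\Lambda^2T^*M$, equal to $1$ on $\ND_K$ and
supported in $\ND_{2K}$. Define $X$ by
\[
  \iota_X\omega_t=\psi(\omega_t)\,d^*\omega_t ,
\]
with $X=0$ where $\psi(\omega_t)=0$. Then $X=P(x,\omega_t)\nabla\omega_t$ with
$P$ smooth and compactly supported. If $[\omega]_T\le1$, the $k$-th derivatives
of $x\mapsto P(x,\omega_t(x))$ are bounded by $C_Kt^{-k/2}$ for $k\le2$. Hence
$\mu_X\le C_K\mu_{\nabla\omega_t}$, and Lemma~\ref{l:flow} applies if $c_2$ is
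small. The maps $\Phi_t$ form an isotopy from their limit $\Phi$ to the
identity.

On the $\sqrt T$-neighbourhood of $U$, Cartan's formula gives
\[
  \partial_t\omega_t+\mathcal L_X\omega_t=-dd^*\omega_t+d\iota_X\omega_t=0 .
\]
Trajectories which meet $U$ stay in this neighbourhood. Therefore
\begin{equation}\label{e:moser}
  \Phi_t^*\omega_T=\omega_t\qquad\text{on }U .
\end{equation}
As $t\downarrow0$, we have $\omega_t\to\omega$ in $L^2$, while $\Phi_t\to\Phi$
uniformly and weakly in $W^{1,p}$. By \eqref{e:weak} in local coordinates,
$\Phi^*\omega_T=\omega$ on $U$.

In matrix form \eqref{e:moser} reads
$(D\Phi_t)^{-1}=\omega_t^{-1}(D\Phi_t)^\top(\omega_T\circ\Phi_t)$. So on $U$ we
have $|(D\Phi_t)^{-1}|\le C_K|D\Phi_t|$ and $|\det D\Phi_t|\le C_K$. A change of
variables bounds $D(\Phi_t^{-1})$ in $L^p(\Phi_t(U))$, uniformly in $t$. Any
compact subset of $\Phi(U)$ lies in $\Phi_t(U)$ for small $t$, and the claim on
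$\Phi^{-1}$ follows.

If $[\omega]_0=0$ and $p'>p$, choose $T'<T$ with $[\omega]_{T'}\le c_2/p'$. For
$t<T'$ the map $\Phi_t$ is the flow from $t$ to $T'$, followed by the fixed
diffeomorphism $\Phi_{T'}$. By Lemma~\ref{l:flow} it is bounded in $W^{1,p'}$,
and we conclude as before.
\end{proof}

Darboux's theorem now follows. Its first part is quantitative, and its second
part covers all continuous forms.

\begin{theorem}\label{t:darboux}
For all $n\ge1$ and $K>0$ there is $c>0$ such that the following holds. Let
$p>2$, and let $\omega$ be a closed $2$-form on an open set
$\Omega\subset\R^{2n}$, with values in $\ND_K$ and $\|\omega\|_{BMO}\le c/p$.
Then every point of $\Omega$ lies in a Darboux chart of class $W^{1,p}$.

If $\omega$ is any continuous symplectic form, or any measurable symplectic
form in $VMO$, then every point lies in a Darboux chart which is of class
$W^{1,p}$ for all $p<\infty$.
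\end{theorem}

\begin{proof}
By translation and scaling we may assume that the point is the origin and that
$B_4\subset\Omega$. Let $\tilde\omega$ be given by Lemma~\ref{l:local} with
$\eps=c/p$, and take $T=1/4$. By \eqref{e:BMO} we have
$[\tilde\omega]_T\le C\eps$. For $x\in B_1$ and $t\le T$ the mean
$\langle\omega\rangle_{B_{\sqrt t}(x)}$ is within $\eps$ of $\ND_K$. By
\eqref{e:BMO} again, $\tilde\omega_t(x)\in\ND_{2K}$ if $c$ is small.

Proposition~\ref{p:moser}, with $U=B_{1/2}$, provides $\Phi$ with
$\Phi^*\tilde\omega_T=\omega$ on $U$. The form $\tilde\omega_T$ is smooth and
symplectic near $\Phi(0)$. Composing $\Phi$ with a smooth Darboux chart at
$\Phi(0)$ and shrinking the domain proves the first statement.

In the second case, the hypotheses of the first statement hold with $p=3$ on a
small ball around the point. By Lemmas~\ref{l:local} and~\ref{l:vanish} we have
$[\tilde\omega]_0=0$, so the last part of Proposition~\ref{p:moser} applies.
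\end{proof}

\begin{remark}[Smooth approximation]
By \eqref{e:moser}, each of these charts is the uniform limit of smooth Darboux
charts for the smooth forms $\tilde\omega_t$. If $\omega$ is continuous, these
forms converge to $\omega$ uniformly on the domain of the chart.
\end{remark}

\section{The global problem}\label{sec:global}

Moser's theorem \cite{Mos} states that on a closed manifold the endpoints of a
smooth path of cohomologous symplectic forms differ by a diffeomorphism
isotopic to the identity. Taking $U=M$ in Proposition~\ref{p:moser} extends it
to rough forms.

\begin{theorem}\label{t:moser}
Let $\omega_*$ be a smooth symplectic form on $M$. There is $c>0$ such that, for
$p>2$, every bounded closed form $\omega$ cohomologous to $\omega_*$ with
$\|\omega-\omega_*\|_\infty\le c/p$ equals $\Phi^*\omega_*$ for a homeomorphism
$\Phi$ isotopic to the identity, with $\Phi,\Phi^{-1}\in W^{1,p}$.

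Let $(\omega^s)_{s\in[0,1]}$ be a path, continuous in the uniform norm, of
cohomologous continuous symplectic forms on $M$. Then all the $\omega^s$ are
pullbacks of one smooth symplectic form by homeomorphisms isotopic to the
identity, which lie with their inverses in $W^{1,p}$ for all $p<\infty$.
\end{theorem}

For a constant path this says that every continuous symplectic form on a
closed manifold is the pullback of a smooth one.

\begin{proof}
By \eqref{e:Linfty} and Lemma~\ref{l:vanish}, there is $T>0$ such that
$[\omega]_T\le Cc/p$ and $\|\omega_t-\omega_*\|_\infty\le Cc/p$ for $t\le T$. If
$c$ is small, Proposition~\ref{p:moser} writes $\omega$ as a pullback of
$\omega_T$. The segment from $\omega_T$ to $\omega_*$ consists of smooth
cohomologous symplectic forms, and Moser's theorem gives the first statement.

In the second statement the path is a compact subset of $C^0$. By
\eqref{e:Linfty} and the density of smooth forms, $[\omega^s]_T$ and
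$\sup_{t\le T}\|\omega^s_t-\omega^s\|_\infty$ tend to $0$ with $T$, uniformly in
$s$. So for one small $T$, Proposition~\ref{p:moser} writes every $\omega^s$ as
a pullback of $\omega_T^s$, with all finite exponents. The forms $\omega_T^s$
are smooth, cohomologous and symplectic, and nearby ones are joined by segments
of such forms. By Moser's theorem they are all pullbacks of $\omega_T^0$.
\end{proof}

\section{Optimality of the exponent}\label{sec:opt}

From now on $n\ge2$. We show that the integrability in Theorem~\ref{t:darboux}
is optimal, even among solutions which are not injective. We use laminates in
the manner of Faraco \cite{Far} and Conti, Faraco and Maggi \cite{CFM}, and
handle them through a homogeneous envelope, compare \cite{KK}. Baire category
was applied to the Jacobian equation in \cite{GKL}.

\begin{theorem}\label{t:opt}
Let $\eps>0$ and $0<\eta<1$. There is a measurable symplectic form $\omega$ on
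$\R^{2n}$ with
\[
  |\omega-\st|\le\eps,\qquad|\omega^n/\st^n-1|\le\eta,
\]
such that for $p=4+55/\eps$ equation \eqref{e:pull} has no solution in
$W^{1,p}(U)$, for any non-empty open set $U$.

For every function $\Gamma:(2,\infty)\to(0,\infty)$ there is a continuous
symplectic form on $\R^{2n}$ such that no solution of \eqref{e:pull}, on any
non-empty open set $U$, satisfies
$\sup_{p>2}\|D\Phi\|_{L^p(U)}/\Gamma(p)<\infty$.
\end{theorem}

The choice $\Gamma(p)=p$ excludes Lipschitz solutions, and also those with
$D\Phi\in BMO$. In the first statement $\eps$ need not be small. Thus for every
$p>4$ Darboux's theorem fails in $W^{1,p}$ for some measurable symplectic form.
We do not know what happens for forms of large oscillation when $2<p\le4$.

Write $e_i=dx_i$ and $e_{ij}=e_i\wedge e_j$. Split $\st=\omega'+\omega''$ with
$\omega'=e_{12}+e_{34}$, and let $U(2)$ be the group of linear isometries of
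$\R^4$ which preserve $\omega'$. For $D>0$ put
\[
  \Sigma_D=\{tR^*e_{13}:\ |t|\le D,\ R\in U(2)\}.
\]
Every $\omega\in\st+\Sigma_D$ satisfies $|\omega-\st|\le D$ and
$\omega^n=\st^n$. For $\rho>0$, the $\rho$-neighbourhood of $\st+\Sigma_D$ is
star-shaped with respect to $\st$. The theorem is a consequence of the
following failure of a priori bounds.

\begin{proposition}\label{p:opt}
Let $D,\rho,L>0$, let $p=4+54/D$, and let $B\subset\R^{2n}$ be a ball. There is
a $1$-form $\alpha\in C_c^\infty(B)$ with $\dist(d\alpha,\Sigma_D)<\rho$
everywhere, such that every solution of $\Phi^*\st=\st+d\alpha$ on $B$ has
$\|D\Phi\|_{L^p(B)}>L$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:opt}]
Let $D=54\eps/55$. Let $\mathcal O$ be the $\rho$-neighbourhood of
$\st+\Sigma_D$, with $\rho$ so small that the two required inequalities hold on
$\mathcal O$. Let $\mathcal Y$ be the closure in $L^1_\loc(\R^{2n})$ of the
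smooth closed forms with values in $\mathcal O$. It is a complete metric space
of measurable symplectic forms. For a ball $B$ and $L>0$, let
$\mathcal Y_{B,L}$ consist of those $\omega\in\mathcal Y$ which admit a solution
on $B$ with $\|D\Phi\|_{L^p(B)}\le L$. By \eqref{e:weak} this set is closed.
Since it is enough to consider countably many $B$ and $L$, the first statement
follows from Baire's theorem once we know that $\mathcal Y_{B,L}$ has empty
interior.

Let $\omega$ be smooth and closed with values in $\mathcal O$, and suppose that
$B$ is centred at the origin. Near the origin $\omega-\st=d\beta$ with
$|\beta|\le C|x|$. For small $r,\delta>0$ choose $\chi\in C_c^\infty(B_r)$ with
$0\le\chi\le1$, $\chi=1$ near the origin and $|x||\nabla\chi|\le\delta$. A slowly
varying function of $\log|x|$ will do. The form
\[
  \omega-d(\chi\beta)=(1-\chi)\omega+\chi\st-d\chi\wedge\beta
\]
takes values in $\mathcal O$ if $\delta$ is small, and it equals $\st$ on a
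small ball. On that ball we add the form $d\alpha$ of Proposition~\ref{p:opt}.
The result lies in $\mathcal Y\setminus\mathcal Y_{B,L}$, and it differs from
$\omega$ by $O(r^{2n})$ in $L^1$. So $\mathcal Y_{B,L}$ has empty interior.

For the second statement let $\mathcal Y$ be the space of continuous closed
forms with $|\omega-\st|\le1/2$, with locally uniform convergence. Define
$\mathcal Y_{B,L}$ by the existence of a solution with
$\|D\Phi\|_{L^p(B)}\le L\Gamma(p)$ for all $p>2$. It is again closed. Any element
of $\mathcal Y$ can be approximated by smooth closed forms with
$|\omega-\st|<1/2$. Such a form can be made constant near the centre of $B$ by
a uniformly small change, because $\omega-\omega(0)=d\beta$ with
$|\beta|\le C|x|^2$. In suitable linear coordinates the constant is $\st$. We
now add $d\alpha$ from Proposition~\ref{p:opt}, with $D=\rho$ as small as we
like and with a bound so large that the defining inequality of
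$\mathcal Y_{B,L}$ fails at $p=4+54/D$. Baire's theorem applies as before.
\end{proof}

It remains to prove the proposition. In dimension four, a closed form which is
pointwise a multiple of a smooth symplectic form is locally a constant multiple
of it. We show that this rigidity is unstable in $L^q$, where $q=p/(p-2)\in(1,2)$
is the exponent conjugate to $p/2$.

We may assume $\rho\le1$. Let $O\subset\Lambda^2\R^4$ be the
$\rho/2$-neighbourhood of $\omega'+\Sigma_D$, and let $Q=(0,1)^4$. For constant
forms $\omega\in O$ and $\sigma\in\Lambda^2\R^4$ define
\[
  V(\omega,\sigma)=\inf\int_Q\dist\bigl(\sigma+d\beta,\ \R\,(\omega+d\alpha)\bigr)^q\,dx .
\]
The infimum is over all $1$-forms $\alpha,\beta\in C_c^\infty(Q)$ such that
$\omega+d\alpha$ takes values in $O$. Clearly $0\le V(\omega,\sigma)\le|\sigma|^q$.

\begin{lemma}\label{l:env}
The function $V$ has the following properties.
\begin{enumerate}
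\item $V(\omega,t\sigma+s\omega)=|t|^qV(\omega,\sigma)$ for $s,t\in\R$.
\item $V(\omega',R^*\sigma)=V(\omega',\sigma)$ for $R\in U(2)$.
\item $V$ is convex along every segment in $O\times\Lambda^2\R^4$ with direction
$(\xi\wedge a,\xi\wedge b)$, where $\xi,a,b$ are covectors.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace $\beta$ by $t\beta+s\alpha$. For (2), fill $Q$ up to a set of
small measure by finitely many disjoint small rotated cubes, and put a rotated
and rescaled competitor in each of them.

For (3), let $(\omega,\sigma)=\lambda(\omega_1,\sigma_1)+(1-\lambda)(\omega_2,\sigma_2)$
with $\omega_1-\omega_2=\xi\wedge a$ and $\sigma_1-\sigma_2=\xi\wedge b$. Take a
smooth $1$-periodic function $h$ with $-\lambda\le h'\le1-\lambda$, such that
$h'=1-\lambda$ and $h'=-\lambda$ on intervals of length close to $\lambda$ and
$1-\lambda$ respectively. Take $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$ and
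$\chi=1$ on a cube of measure close to $1$, and set
\[
  (\alpha,\beta)=k^{-1}\chi(x)\,h(k\xi\cdot x)\,(a,b).
\]
Then $(\omega+d\alpha,\sigma+d\beta)$ stays within $O(1/k)$ of the segment, so
the pair is admissible for large $k$. It equals $(\omega_1,\sigma_1)$ and
$(\omega_2,\sigma_2)$ on open sets of measure close to $\lambda$ and
$1-\lambda$. We almost fill these sets with finitely many disjoint cubes and add
rescaled almost minimizers there. The integrand is bounded on the small set
which remains. Hence
$V(\omega,\sigma)\le\lambda V(\omega_1,\sigma_1)+(1-\lambda)V(\omega_2,\sigma_2)$.
\end{proof}

\begin{lemma}\label{l:zero}
If $p=4+54/D$, then $V(\omega',e_{12})=0$.
\end{lemma}

\begin{proof}
Put $V_0=V(\omega',e_{12})$. For $\tau=\xi\wedge b$ and $0<\lambda<1$ we have
\[
  (\omega,\tau)=\lambda\bigl(\omega+\xi\wedge a,\ \tau/\lambda\bigr)
  +(1-\lambda)\Bigl(\omega-\frac\lambda{1-\lambda}\,\xi\wedge a,\ 0\Bigr).
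\]
If this segment lies in $O\times\Lambda^2\R^4$, Lemma~\ref{l:env} gives
\begin{equation}\label{e:steer}
  V(\omega,\tau)\le\lambda^{1-q}\,V(\omega+\xi\wedge a,\tau).
\end{equation}
Let $u,v\in\R$, $0<|\delta|<D$ and $\lambda=1-|\delta|/D$. We apply
\eqref{e:steer} first with $\xi=e_1$ and then with $\xi=e_3$, each time followed
by Lemma~\ref{l:env}(1):
\[
\begin{aligned}
  V(\omega',\ ue_{13}+ve_{12})
   &\le\lambda^{1-q}\,V(\omega'+\delta e_{13},\ ue_{13}+ve_{12})\\
   &=\lambda^{1-q}\,V(\omega'+\delta e_{13},\ (u-\delta v)e_{13}-ve_{34})\\
   &\le\lambda^{2(1-q)}\,V(\omega',\ (u-\delta v)e_{13}-ve_{34})\\
   &=\lambda^{2(1-q)}\,V(\omega',\ (u-\delta v)e_{13}+ve_{12}).
\end{aligned}
\]
Both steps are allowed, because they only involve forms $\omega'+te_{13}$ with
$|t|\le|\delta|/(1-\lambda)=D$. If $uv\ne0$, we iterate $k$ times with
$\delta=u/(kv)$ and let $k\to\infty$. This yields
\[
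  V(\omega',\ ue_{13}+ve_{12})\le|v|^q\exp\Bigl(\frac{2(q-1)|u|}{D|v|}\Bigr)V_0,
\]
which also holds for $u=0$. The group $U(2)$ acts transitively on unit
covectors, and the stabilizer of $e_1$ rotates the plane of $e_3$ and $e_4$. So
every decomposable form $\tau$ is equivalent under $U(2)$ to some
$ue_{13}+ve_{12}$, with $v=\tau\cdot\omega'$ and $|u|\le|\tau|$. Hence
\begin{equation}\label{e:decomp}
  V(\omega',\tau)\le|\tau\cdot\omega'|^q\,e^{6(q-1)/D}\,V_0
  \qquad\text{if }\tau\text{ is decomposable and }|\tau|\le3|\tau\cdot\omega'| .
\end{equation}

Now let $\nu=(e_1+e_4)\wedge(e_2+e_3)$. Expanding the products, one checks that
\[
\begin{aligned}
  \tau_+&:=e_{12}+\tfrac6{25}\nu+\tfrac15\omega'=\tfrac1{25}(6e_1+e_4)\wedge(6e_2+e_3),\\
  \tau_-&:=e_{12}-\tfrac6{25}\nu-\tfrac25\omega'=\tfrac1{25}(3e_1-2e_4)\wedge(3e_2-2e_3).
\end{aligned}
\]
Here $\tau_+\cdot\omega'=\frac75$, $|\tau_+|=\frac{37}{25}$ and
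$\tau_-\cdot\omega'=\frac15$, $|\tau_-|=\frac{13}{25}$. By convexity in the
direction $(0,\nu)$, Lemma~\ref{l:env}(1) and \eqref{e:decomp},
\[
  V_0\le\tfrac12V(\omega',\tau_+)+\tfrac12V(\omega',\tau_-)
  \le\kappa(q)\,e^{6(q-1)/D}\,V_0,
\]
where $\kappa(q)=\frac12\bigl((7/5)^q+(1/5)^q\bigr)$. The function $\kappa$ is
log-convex, with $\kappa(1)=4/5$ and $\kappa(2)=1$. So $\kappa(q)\le(4/5)^{2-q}$,
and the logarithm of the factor in front of $V_0$ is at most
\[
  \frac{6(q-1)}D-(2-q)\log\frac54=\frac{12-54\log(5/4)}{(p-2)D}.
\]
This is negative, since $\log(5/4)>0.223$. As $V_0$ is finite, it must vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:opt}]
By Lemma~\ref{l:zero}, for every $j\ge1$ there are $1$-forms
$\alpha_j,\beta_j\in C_c^\infty(Q)$ and a function $\phi_j$ such that
$\omega_j'=\omega'+d\alpha_j$ takes values in $O$ and $\sigma_j=e_{12}+d\beta_j$
satisfies
\begin{equation}\label{e:almost}
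  \|\sigma_j-\phi_j\omega_j'\|_{L^q(Q)}\le1/j .
\end{equation}
We extend these objects periodically to $\R^4$ and pull them back to
$\R^{2n}=\R^4\times\R^{2n-4}$. For a $2$-form $\zeta$ on $\R^4$ let
\[
  H(\zeta)=(n-1)(\omega'')^{n-2}+\tbinom{n-1}2\,\zeta\wedge(\omega'')^{n-3},
\]
with $H=1$ if $n=2$. Then $\zeta\wedge H(\zeta)=(\zeta+\omega'')^{n-1}$. Put
\[
  \Theta_j=\sigma_j\wedge H(\omega_j'),\qquad\Theta=e_{12}\wedge H(\omega').
\]
All factors are closed, so $\Theta_j=\Theta+d\gamma_j$ with $\gamma_j$ smooth and
bounded. The forms $H(\omega_j')$ are bounded uniformly in $j$, and
\begin{equation}\label{e:Theta}
  \Theta_j-\phi_j(\omega_j'+\omega'')^{n-1}=(\sigma_j-\phi_j\omega_j')\wedge H(\omega_j').
\end{equation}

Fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on a smaller ball
$B'$, and set
\[
  \tilde\alpha_j(x)=k_j^{-1}\chi(x)\,\alpha_j(k_jx),
\]
where only the coefficients are rescaled. Since $O$ is star-shaped with respect
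to $\omega'$, we can choose $k_j\ge1$ so large that
\[
  \dist(d\tilde\alpha_j,\Sigma_D)<\rho,\qquad
  k_j^{-1}\bigl(\|\alpha_j\|_\infty+\|\gamma_j\|_\infty\bigr)\le1/j .
\]
In particular $d\tilde\alpha_j\to0$ in the sense of distributions. We claim that
one of the $\tilde\alpha_j$ has the required property. Otherwise there are maps
$\Phi_j$ with $\Phi_j^*\st=\st+d\tilde\alpha_j$ and
$\|D\Phi_j\|_{L^p(B)}\le L$. After subtracting constants and passing to a
subsequence, $\Phi_j\rightharpoonup\Phi$ in $W^{1,p}(B)$. By \eqref{e:weak} we
have $\Phi^*\st=\st$.

Call a constant $2$-form $\vartheta$ primitive if $\vartheta\wedge\st^{n-1}=0$.
For such a form, $\vartheta_j=\Phi_j^*\vartheta$ is closed and bounded in
$L^{p/2}(B)$, and on $B'$
\[
  \vartheta_j\wedge\bigl(\omega_j'(k_jx)+\omega''\bigr)^{n-1}
  =\Phi_j^*(\vartheta\wedge\st^{n-1})=0 .
\]
Let $f\in C_c^\infty(B')$. Integrating by parts,
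\[
  \int f\,\vartheta_j\wedge\Theta
  =\int f\,\vartheta_j\wedge\Theta_j(k_jx)
   +k_j^{-1}\int df\wedge\vartheta_j\wedge\gamma_j(k_jx).
\]
The first integral on the right is $O(1/j)$ by \eqref{e:Theta},
\eqref{e:almost}, periodicity and H\"older's inequality. The second term is
$O(1/j)$ by the choice of $k_j$. Using \eqref{e:weak} once more, we find that
almost everywhere in $B'$
\[
  \Phi^*\vartheta\wedge\Theta=0\qquad\text{for all primitive }\vartheta .
\]
At almost every point $D\Phi$ is a symplectic matrix, so pullback by it maps the
primitive forms onto themselves. Since $e_{12}-e_{34}$ is primitive, it follows
that $(e_{12}-e_{34})\wedge\Theta=0$. But
\[
  (e_{12}-e_{34})\wedge\Theta=-(n-1)\,e_{12}\wedge e_{34}\wedge(\omega'')^{n-2}\ne0,
\]
and this contradiction proves the claim.
\end{proof}

\end{document}
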